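\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\Fq}{{\mathbb F}_q}
\nc{\Ql}{\overline{\mathbb Q}_\ell}
\nc{\Coh}{{\mathcal C}oh}
\nc{\M}{{\mathcal M}}
\nc{\Ss}{{\mathcal S}}
\nc{\Li}{{\mathcal L}}
\nc{\F}{{\mathcal F}}
\nc{\G}{{\mathcal G}}
\nc{\K}{{\mathcal K}}
\nc{\B}{{\mathcal B}}
\nc{\V}{{\mathcal V}}
\nc{\Y}{{\mathcal Y}}
\nc{\OO}{{\mathcal O}}
\nc{\LL}{{\mathbf L}}
\nc{\EE}{{\mathcal E}xt}
\nc{\Hom}{\on{Hom}}
\nc{\Ext}{\on{Ext}}
\nc{\Aut}{\on{Aut}}
\nc{\rk}{\on{rk}}
\nc{\Fr}{\on{Fr}}
\nc{\ep}{\epsilon}
\nc{\ka}{\kappa}
\nc{\ol}{\overline}
\nc{\inj}{\hookrightarrow}
\nc{\sh}[1]{\langle #1\rangle}

\begin{document}

\title[Laumon's construction and the residual spectrum]
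{Geometric realization of residual automorphic forms by Laumon's construction}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Frenkel, Gaitsgory, Kazhdan and Vilonen showed that Laumon's construction,
applied to a geometrically irreducible local system $E$ of rank $n$ on a curve
over a finite field, yields the Shalika--Piatetski-Shapiro function, that is,
the cusp form on $GL_n$ attached to $E$. We show that the construction can be
iterated, and that its $m$th iterate yields the residual (Speh) form on
$GL_{nm}$ attached to $E$. The identity is proved for sheaves, in every degree
and every positive characteristic: the $m$th iterate descends to an
irreducible perverse sheaf on the stack of coherent sheaves of rank $nm$. We
compute all the constant terms of this sheaf and prove that it is a Hecke
eigensheaf for the Arthur parameter $E\otimes\on{Sym}^{m-1}$.
\end{abstract}

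\maketitle

\section{Introduction}

\subsection{}
Fix a smooth projective geometrically connected curve $X$ over $\Fq$. Let $E$
be a geometrically irreducible $\ell$--adic local system of rank $n$ on $X$,
and $\sigma$ the corresponding Galois representation. Following Drinfeld
\cite{Dr}, Laumon \cite{La1,La2} attached to $E$ a perverse sheaf $\Li_E$ on
the stack $\Coh_0$ of torsion sheaves. By $n-1$ Fourier transforms he turned
it into a complex $\Ss'_E$ on the stack of rank $n$ bundles with a section.

The main theorem of Frenkel, Gaitsgory, Kazhdan and Vilonen
(\cite{FGKV}, Theorem 3.1) says that the trace function $S'_E$ is the function
$f'_\sigma$ of Shalika \cite{Sha} and Piatetski-Shapiro \cite{PS}. By
\cite{Laf}, the latter is the pull-back of the cusp form attached to $\sigma$.
Frenkel, Gaitsgory and Vilonen \cite{FGV} and Gaitsgory \cite{Ga} then proved
that, over a suitable open substack, Laumon's complex itself descends, and that
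it gives rise to a cuspidal Hecke eigensheaf.

\subsection{}
Cusp forms are only a part of the discrete spectrum. By M\oe glin and
Waldspurger \cite{MW}, $\sigma$ gives rise to a square-integrable automorphic
form $f_{\sigma,m}$ on $GL_{nm}$ for each $m\geq1$. For $m\geq2$ it is an
iterated residue of an Eisenstein series, and its Whittaker coefficients
vanish. The purpose of this paper is to extend the theorem of \cite{FGKV},
together with the descent theorem, from $m=1$ to all $m$.

Laumon's construction accepts as its input a complex on the stack $\Coh_r$ of
coherent sheaves of any rank $r$. Its output lives on the stack of sheaves of
rank $r+n$ with a section. Whenever the output descends to $\Coh_{r+n}$, it can
be fed back in. We prove that, starting from $\Li_E$, this process never stops.
It produces perverse sheaves
$$\Li_E=\Ss_{E,0},\quad \Ss_{E,1},\quad \Ss_{E,2},\ \ldots
\qquad\text{on}\qquad \Coh_0,\quad \Coh_n,\quad \Coh_{2n},\ \ldots,$$
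irreducible on each component, and the function of $\Ss_{E,m}$ on vector
bundles is $f_{\sigma,m}$. The precise statements are Theorems \ref{main} and
\ref{fun}.

\subsection{}
For functions, the closest result is due to Jiang and Liu \cite{JL}, who
extended the Shalika--Piatetski-Shapiro expansion to the discrete spectrum over
number fields. They start from the residual form and expand it. We go in the
opposite direction, and use no Eisenstein series to construct $\Ss_{E,m}$.
Formula \eqref{expansion} below is an unramified counterpart of their
expansion.

Hecke eigensheaves for Arthur parameters are discussed by Frenkel and Ng\^o
\cite{FN}. The basic example is the constant sheaf, which belongs to our case
$n=1$. Ben-Zvi, Sakellaridis and Venkatesh \cite{BSV} approach such objects
from the spectral side of the categorical Langlands equivalence (for which, in
positive characteristic, see \cite{GR}). That equivalence is not used here. We
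know of no earlier construction of the Drinfeld--Laumon type when $n,m\geq2$.

\subsection{}
The main point is descent. We iterate the construction twice, using two
different sections, and prove that the order of the sections is immaterial.
This is a geometric form of the root exchange of Ginzburg, Rallis and Soudry
\cite{GRS}; more specifically, of the passage between the Zelevinsky and
Shalika models of a Speh representation studied by Lapid and Mao \cite{LM}.

In \cite{FGV} one first proves that the extensions by zero in Laumon's
construction are clean, and deduces descent. For $m\geq2$ we reverse the order:
descent comes first, and cleanness follows from it by Fourier inversion. From
\cite{FGV} we borrow the use of contracting ${\mathbb G}_m$--actions, and the
idea of deducing the Hecke property from the behavior of a sheaf under
extensions by torsion sheaves.

\subsection{}
The paper is arranged as follows.

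Sect.~2 contains the definitions, the results we quote, and the main theorems.

In Sect.~3 we prove a local statement, which extends the known descent for
$m=1$ to the whole stack.

In Sect.~4 we prove that two sections can be exchanged.

In Sect.~5 we construct the sheaves $\Ss_{E,m}$ and find their constant terms.

In Sect.~6 we establish the Hecke property and identify the functions.

Sect.~7 contains two complements and some open problems.

\subsection{}\label{conv}
From now on the ground field $k$ is finite, or algebraically closed of positive
characteristic, and $\ell$ is invertible in $k$. Over $\Fq$ we use Weil sheaves.
We write $\sh{a}=[a](a/2)$ and let the Frobenius act on $\Ql(1/2)$ by
$-q^{-1/2}$, so that $\sh{a}$ multiplies trace functions by $q^{-a/2}$.
``Irreducible'' will always mean geometrically irreducible.

We write complexes as if they were functions. Substitution is the $*$--inverse
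image, multiplication is the tensor product, and $\int_y$ is the $!$--direct
image along the morphism which forgets $y$. For a regular function $\phi$, we
denote by $\psi(\phi)$ the inverse image of a fixed non-trivial Artin--Schreier
sheaf. An equality means an isomorphism of complexes on the stack of the free
variables; if this stack is not of finite type, then on each open substack of
finite type. Besides base change and the projection formula, we use the
following standard facts.

\smallskip
{\em Orthogonality.} Let $\phi$ be affine-linear on the fibers of a torsor under
a vector bundle, or a vector bundle stack, of rank $r$. The integral of
$\psi(\phi)$ along the fibers is supported on the closed locus where the linear
part of $\phi$ vanishes, and equals $\psi(\phi)\sh{-2r}$ there.

\smallskip
{\em Fourier transform} \cite{La3}. The Fourier--Deligne transform satisfies
the inversion formula and preserves irreducible perverse sheaves.

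\smallskip
{\em Smooth descent} (\cite{BBD}, 4.2.5--4.2.6). The shifted inverse image
under a smooth surjection with geometrically connected fibers is fully faithful
on perverse sheaves. It preserves and reflects perversity and irreducibility.

\smallskip
{\em Contraction.} Let $\pi$ be a vector bundle with zero section $z$, and $\K$
a complex on it which is equivariant under dilations. Then $z^!\K=\pi_!\K$ and
$z^*\K=\pi_*\K$.

\section{Background and the iterated Laumon construction}

\subsection{Residual forms}\label{resid}
In this subsection $k=\Fq$. Identify $\Ql$ with ${\mathbb C}$ so that
$q^{1/2}>0$, and assume that $|\det\sigma|=1$; this can be arranged by a
constant twist of $E$. Let $M_N$ be the set of isomorphism classes of rank $N$
bundles on $X$. For a closed point $x$ with residue field $k_x$ of cardinality
$q_x$, let $(T^i_xf)(M)$ be the sum of $f(M')$ over all
$M\subset M'\subset M(x)$ with $\dim_{k_x}M'/M=i$. Put
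$$\sigma_m(\Fr_x)=\bigoplus_{j=0}^{m-1}q_x^{\,j-(m-1)/2}\sigma(\Fr_x).$$

\begin{thm}[\cite{Laf,MW,JS}]\label{MWthm}
Let $N=nm$. Up to a scalar, there is exactly one non-zero function
$f=f_{\sigma,m}$ on $M_N$ such that
\begin{equation}\label{eigen}
T^i_xf=q_x^{i(N-i)/2}\on{Tr}\bigl(\wedge^i\sigma_m(\Fr_x)\bigr)f
\end{equation}
for all $x$ and $i=1,\ldots,N$, and
$\sum_{\deg M=d}|f(M)|^2/|\Aut M|<\infty$ for all $d$.
\end{thm}

This function is the spherical vector of the Speh representation. It is
cuspidal only for $m=1$. We will use only its uniqueness.

\subsection{Laumon's functor}
Let $g$ be the genus of $X$, $\ka=g-1$, and $\Omega$ the canonical bundle. The
stack $\Coh_r$ of coherent sheaves of generic rank $r$ is smooth. Its connected
components $\Coh^d_r$ are indexed by the degree. We denote by
$\M_r\subset\Coh_r$ the open substack of vector bundles. Set
$$\chi(P,Q)=\dim\Hom(P,Q)-\dim\Ext^1(P,Q).$$
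By Riemann--Roch, $\chi(P,Q)=\rk P\deg Q-\rk Q\deg P-\ka\rk P\rk Q$. The
extensions $0\to P\to M\to Q\to0$ form a vector bundle stack $\EE(Q,P)$ of rank
$-\chi(Q,P)$ over the stack of pairs $(P,Q)$.

For a line bundle $A$ on $X$ put $A_i=A\otimes\Omega^{1-i}$. Let $\Coh_{r,A}$
classify pairs $(M,s)$ with $M\in\Coh_r$ and $s:A\inj M$ an injective map of
sheaves, and let $p_A:\Coh_{r,A}\to\Coh_r$ forget $s$. A complex on $\Coh_{r,A}$
is always understood to be extended by zero to non-injective maps $s$.

A pair $(M,s)$ amounts to the sheaf $M/s=M/s(A)$ and an extension
$e\in\EE(M/s,A)$. Serre duality pairs $e$ with maps $t:A_2\to M/s$; we denote the
pairing by $e\cdot t$. For a complex $f$ on $\Coh_{r,A_2}$ and a complex $\G$ on
$\Coh_r$, define complexes on $\Coh_{r+1,A}$ by
$$(\Phi f)(M,s)=\int_{t:A_2\to M/s}\psi(e\cdot t)\,f(M/s,t),\qquad
(\gamma^*\G)(M,s)=\G(M/s).$$
Laumon's functor is $\Lambda_A=\Phi^{n-1}\gamma^*$, where $\gamma^*$ is taken for
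the line bundle $A_n$. It takes values on $\Coh_{r+n,A}$. Explicitly,
\begin{equation}\label{Lambda}
(\Lambda_A\G)(M,s)=\int_J\psi(\beta(J))\,\G(M/J).
\end{equation}
Here $J$ runs over flags $0=J_0\subset J_1\subset\ldots\subset J_n=J\subset M$
with isomorphisms $A_i\simeq J_i/J_{i-1}$, the first of which is $s$, and
$\beta(J)$ is the sum of the classes of $J_{i+1}/J_{i-1}$ in
$\Ext^1(A_{i+1},A_i)=k$. All these $J$ have degree
$\delta_A=n\deg A-n(n-1)\ka$. On vector bundles,
$\Lambda_{\Omega^{n-1}}\Li_E$ is the complex $\Ss'_E$ of \cite{FGKV}.

We now normalize $\Lambda_A$. Put
$$\ep_A(M)=(n-1)(\deg M-\rk M\deg A)+\ka\Bigl((n^2+1)\rk M-\sum_{i=1}^ni^2\Bigr).$$
Riemann--Roch gives
\begin{equation}\label{eps}
\ep_A(M)+\chi(A,M)=-\sum_{i=1}^n\chi(M/J_i,A_i).
\end{equation}
Let $\omega(A)$ be the fiber at $A$ of the multiplicative rank one local system
on $\on{Pic}X$ attached to $\det E$. It matters only over $\Fq$, where the
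Frobenius acts on $\omega(\OO(x))$ by $\det\sigma(\Fr_x)$. Set
$$\LL_A\G=\omega(A_n)\otimes\Lambda_A\G\,\sh{\ep_A}.$$

\subsection{The sheaf $\Li_E$}
The next theorem collects what we need to know about Laumon's sheaf. For part
(2) see also \cite{FGKV}, Sect.~3.3.

\begin{thm}[\cite{La1}, Sects.~3--4]\label{laumon}
{\em (1)} The sheaf $\Li_E$ is perverse and irreducible on each $\Coh^d_0$. It is
invariant under tensoring with line bundles, and multiplicative for direct sums
with disjoint supports. On $\Coh^1_0=X\times B{\mathbb G}_m$ it is the inverse
image of $E$.

{\em (2)} Identify the sheaves of length $j$ supported at a rational point $x$
with nilpotent $j\times j$ matrices modulo conjugation. There $\Li_E$ equals
$({\mathcal S}p_j\otimes E_x^{\otimes j})^{S_j}$, where ${\mathcal S}p_j$ is the
direct image of $\Ql$ under the Springer resolution.

{\em (3)} For torsion sheaves $P,Q$ we have
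$\int_{T\in\EE(Q,P)}\Li_E(T)=\Li_E(P)\Li_E(Q)$.
\end{thm}

\begin{thm}[\cite{FGV}, Sects.~3 and 5--7; \cite{Ga}]\label{fgv}
There is a line bundle $L$ with the following property for all sufficiently
large $d$. Over the open substack $\{M:\Hom(M,L)=0\}$ of $\Coh^d_n$, the complex
$\LL_{\Omega^{n-1}}\Li_E$ is the inverse image of a perverse sheaf, whose
restriction to vector bundles is non-zero.
\end{thm}

In \cite{FGV} it is assumed that $g\geq2$, which is automatic if $n\geq2$. For
$n=1$ the theorem is geometric class field theory. Tensoring with line bundles,
we can restate it as follows. Given $d$ and an open substack $U\subset\Coh^d_n$
of finite type, for every $B$ of sufficiently negative degree the complex
$\LL_B\Li_E$ descends over $U$. Moreover, for such $B$ it has a non-zero stalk
at some $(M,s)$ with $M\in\M^d_n$.

\subsection{Main theorem}
The Hecke functors from $\M_N$ to $X\times\M_N$ are
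$$(H^i\K)(x,M)=\int_{M'}\K(M')\,\sh{i(N-i)},$$
where $M\subset M'\subset M(x)$ and $M'/M$ has length $i$. Put
$$E_m=E\sh{m-1}\oplus E\sh{m-3}\oplus\ldots\oplus E\sh{1-m}.$$
We regard $E_m$ as a graded local system, and form its exterior powers without
Koszul signs.

\begin{thm}\label{main}
Let $E$ be an irreducible local system of rank $n$ on $X$. There are perverse
sheaves $\Ss_m=\Ss_{E,m}$ on $\Coh_{nm}$, $m\geq0$, such that $\Ss_0=\Li_E$ and
the following holds for all $m\geq1$. Put $N=nm$.

{\em (1)} For every line bundle $A$ we have $\LL_A\Ss_{m-1}=p_A^*\Ss_m$ on
$\Coh_{N,A}$.

{\em (2)} For every $d$, the sheaf $\Ss_m$ is irreducible on $\Coh^d_N$ and
non-zero on $\M^d_N$.

{\em (3)} Let $\rk P+\rk Q=N$. The constant term
$\int_{M\in\EE(Q,P)}\Ss_m(M)$ vanishes unless $\rk P=na$ and $\rk Q=nb$ with
integers $a,b\geq0$. In that case it equals
$$\Ss_a(P)\,\Ss_b(Q)\,\sh{(n+1)(b\deg P-a\deg Q)}.$$

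{\em (4)} On $X\times\M_N$ we have $H^i\Ss_m=\wedge^iE_m\boxtimes\Ss_m$ for
$i=1,\ldots,N$.
\end{thm}

Put $\Ss'_{E,m}=\LL_{\Omega^{n-1}}\Ss_{E,m-1}$. Over $\Fq$, let $S'_{E,m}$ be its
trace function on the set of all pairs $(M,s)$ with $M\in M_N$ and
$s:\Omega^{n-1}\inj M$. For $m=1$ this is the function $S'_E$ of \cite{FGKV},
multiplied by a power of $q$ which makes the central character unitary.

\begin{thm}\label{fun}
In the setting of Sect.~\ref{resid}, the forms $f_{\sigma,m}$ can be normalized
so that
$$S'_{E,m}(M,s)=f_{\sigma,m}(M)$$
for all $m\geq1$ and all $(M,s)$. For $m\geq2$ and any line subbundle
$A\subset M$ we then have
\begin{equation}\label{expansion}
f_{\sigma,m}(M)=q^{-\ka n^2(m-1)}\sum_{V}
q^{(n-1)(m\deg V-\deg M)/2}f_{\sigma,1}(V)\,f_{\sigma,m-1}(M/V),
\end{equation}
where $V$ runs over the rank $n$ subbundles of $M$ containing $A$. Only finitely
many terms are non-zero.
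\end{thm}

We record a consequence of Theorem \ref{main}(3). If $T$ is a torsion sheaf and
$Q$ a bundle of rank $nm$, then $\EE(Q,T)$ is the classifying stack of the vector
bundle $\Hom(Q,T)$, of rank $nm\deg T$. Every complex on it comes from the base.
Hence, on the stack of extensions $0\to T\to M\to Q\to0$,
\begin{equation}\label{tors}
\Ss_m(M)=\Li_E(T)\,\Ss_m(Q)\,\sh{-(n-1)m\deg T}.
\end{equation}

\section{A local statement}

Our induction needs the case $m=1$ of Theorem \ref{main}(1) also at sheaves
outside the open substack of Theorem \ref{fgv}. This will be supplied by the
following proposition (compare \cite{La2}, Expos\'e I, Conjecture 3.3).

\begin{prop}\label{local}
For a line bundle $A$ and a closed point $x$ we have, on $\Coh_{n,A}$,
$$(\LL_{A(-x)}\Li_E)(M,s|_{A(-x)})=(\LL_A\Li_E)(M,s).$$
\end{prop}

\subsection{Derivatives of $\Li_E$}
We imitate the derivatives of Bernstein and Zelevinsky \cite{BZ}. Put
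$\tau_i=A_i/A_i(-x)$. A torsion sheaf $T$ with an embedding $\tau_i\inj T$ amounts
to a pair $(T',\eta)$, where $T'=T/\tau_i$ and $\eta\in\EE(T',\tau_i)$. Serre
duality pairs $\eta$ with maps $u:\tau_{i+1}\to T'$. The sign of this pairing
will be chosen in Sect.~\ref{prooflocal}; it plays no role for the moment.

Define complexes $g_i$ on the stacks of embeddings $\tau_i\inj T$ inductively.
Let $g_1=\Li_E(T)$. Put
$$\hat g_i(T',u)=\int_\eta\psi(-\eta\cdot u)\,g_i(T',\eta),$$
and let $g_{i+1}$ be the restriction of $\hat g_i$ to injective $u$. Then
\begin{equation}\label{inv}
g_i(T',\eta)=\int_u\psi(\eta\cdot u)\,\hat g_i(T',u).
\end{equation}
Indeed, $V=\Hom(A_{i+1},T')$ and $W=\Hom(A_{i+1}(-x),T')$ are vector bundles of
the same rank, $\Hom(\tau_{i+1},T')$ is the kernel of $V\to W$, and
$\EE(T',\tau_i)=[V^*/W^*]$. So \eqref{inv} is the Fourier inversion formula for
$W^*$--equivariant complexes on $V^*$.

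\begin{lem}\label{deriv}
$g_n(T',\eta)=\omega(\OO(x))\otimes\Li_E(T')$.
\end{lem}

\begin{proof}
By Theorem \ref{laumon}(3), $\hat g_j(T',0)=w_j\otimes\Li_E(T')$, where
$$w_j=\int_R\psi(-\beta(R))\,\Li_E(R).$$
Here $R$ runs over the successive extensions of $\tau_1,\ldots,\tau_j$, and
$\beta(R)$ is the sum of the $j-1$ pairings.

Suppose that $x$ is rational. The stack of all $R$ is the quotient of the space
${\mathfrak n}$ of strictly upper triangular $j\times j$ matrices by the
unipotent group with Lie algebra ${\mathfrak n}$, and $\beta$ is a non-degenerate
character of ${\mathfrak n}$. The integral of $\psi(-\beta){\mathcal S}p_j$ over
${\mathfrak n}$ is an integral over pairs $({\mathfrak n}',y)$, where
${\mathfrak n}'$ is the nilradical attached to a flag and
$y\in{\mathfrak n}\cap{\mathfrak n}'$. The character $\beta$ vanishes on
${\mathfrak n}\cap{\mathfrak n}'$ only on the big Bruhat cell. So the integral is
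the compactly supported cohomology $\Ql\sh{-j(j-1)}$ of this cell. Restriction
to $y=0$ identifies it with the top cohomology of the flag variety, on which
$S_j$ acts by the sign character. Dividing by the unipotent group cancels the
shift, and Theorem \ref{laumon}(2) gives $w_j=\wedge^jE_x$.

Every non-zero $u$ is injective. For $j>n$, the complex $\hat g_j$ therefore
vanishes at $u=0$ and equals $g_{j+1}$ elsewhere. By \eqref{inv} and induction
on the length of $T'$, we get $g_j=0$ for all $j>n$. Hence $\hat g_n$ is supported
at $u=0$, and the lemma follows from \eqref{inv}.

If $x$ is not rational, all the integrals factor over $\ol k$ as products over
the geometric points above $x$. So $\hat g_n$ is again supported at $u=0$, and
$w_n$ is a line in degree $0$. The trace of the Frobenius on $w_n$ is given by
the sum just computed, taken over $k_x$, and so equals $\det\sigma(\Fr_x)$.
\end{proof}

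\subsection{Proof of Proposition \ref{local}}\label{prooflocal}
For $(M,s)\in\Coh_{n-i+1,A_i}$ put
$$F_i(M,s)=\int_J\psi(\beta(J))\,g_i(\tau_i\inj M/J).$$
Here $J\subset M$ runs over flags with successive quotients
$A_i(-x),\ldots,A_n(-x)$ which begin with $s|_{A_i(-x)}$, and the embedding of
$\tau_i$ is induced by $s$. Thus $F_1=(\Lambda_{A(-x)}\Li_E)(M,s|_{A(-x)})$, while
$F_n=\omega(\OO(x))\otimes\gamma^*\Li_E$ by Lemma \ref{deriv}. In rank $n$ we have
$\ep_{A(-x)}-\ep_A=n(n-1)\deg x$. So it suffices to show that
\begin{equation}\label{step}
F_i=\Phi F_{i+1}\,\sh{-2(n-i)\deg x},\qquad 1\leq i<n.
\end{equation}

Put $\ol M=M/s$ and $M^+=M/s(A_i(-x))$, so that $M^+/\tau_i=\ol M$. Let $e$ and
$e^+$ be the classes of $M$ as an extension of $\ol M$ and of $M^+$. To give $J$
is to give a flag $\ol J\subset\ol M$ with quotients
$A_{i+1}(-x),\ldots,A_n(-x)$, together with a lift $\lambda:\ol J\to M^+$. The
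lifts form a torsor under the vector bundle $\Hom(\ol J,\tau_i)$, of rank
$(n-i)\deg x$. The sheaf $M/J=M^+/\lambda(\ol J)$ is an extension $\eta_\lambda$ of
$\ol M/\ol J$ by $\tau_i$. Substituting \eqref{inv}, we find
$$F_i=\int_{\ol J,u}\psi(\beta(\ol J))\,\hat g_i(\ol M/\ol J,u)\int_\lambda\psi(\phi),
\qquad \phi=e^+\cdot\lambda|_{A_{i+1}(-x)}+\eta_\lambda\cdot u.$$

The function $\phi$ is affine-linear in $\lambda$, and its linear part lies in
$\Hom(\ol J,\tau_i)^*=\Ext^1(\tau_{i+1},\ol J)$. Up to universal signs, the first
summand contributes the push-out of
$$0\to A_{i+1}(-x)\to A_{i+1}\to\tau_{i+1}\to0$$
along $A_{i+1}(-x)\inj\ol J$, and the second contributes the pull-back of
$0\to\ol J\to\ol M\to\ol M/\ol J\to0$ along $u$. We choose the sign of the pairing
$\eta\cdot u$ so that the two signs are opposite. By orthogonality, only those
$(\ol J,u)$ contribute for which the two extensions are isomorphic.

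Such an isomorphism is unique, since $\Hom(\tau_{i+1},\ol J)=0$. It is the same
thing as a map $t:A_{i+1}\to\ol M$ which extends the embedding of $A_{i+1}(-x)$ and
induces $u$. In particular $u$ is injective on this locus, and
$\hat g_i=g_{i+1}$ there.

On this locus $\phi$ does not depend on $\lambda$. To compute it, take a
$\lambda$ which extends to the vector bundle $\ol J+t(A_{i+1})$. Then
$u^*\eta_\lambda$ splits, so $\eta_\lambda\cdot u=0$. Both
$e^+\cdot\lambda|_{A_{i+1}(-x)}$ and $e\cdot t$ are the image of
$(\lambda t)^*e^+\in H^1(X,\Omega(-x))$ in $H^1(X,\Omega)$. Hence
$\phi=e\cdot t$. Integrating first over $\ol J$ and then over $t$, we obtain
\eqref{step}.\qed

\section{Exchange of two sections}

\subsection{Partial Fourier transforms}
Let $A,B$ be line bundles. Let $\Y_{A,B}$ classify triples $(M,s,s')$ such that
$(s,s'):A\oplus B\to M$ is injective. As before, complexes are extended by zero
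to non-injective maps. Such a triple amounts to the cokernel $\ol M$ together
with the extensions $e\in\EE(\ol M,A)$ and $e'\in\EE(\ol M,B)$ given by $M/s'$ and
$M/s$. A bar over a map will denote its projection to $\ol M$. Put
$h(A,B)=\dim\Hom(A,B)$.

We define four functors with values on $\Y_{A,B}$:
\begin{align*}
(\Phi_1f)(M,s,s')&=\int_{t:A_2\to M/s}\psi(e\cdot\ol t)\,f(M/s,t,s'),\\
(\Phi_{12}f)(M,s,s')&=\int_{t:A_2\to\ol M,\ t':B_2\to\ol M}
\psi(e\cdot t+e'\cdot t')\,f(\ol M,t,t'),\\
(U_2f)(M,s,s')&=\int_{v:B\to A}f(M,s,s'+sv)\,\sh{2h(B,A)},\\
(\pi_1^*f)(M,s,s')&=f(M/s,s').
\end{align*}
Here $f$ lives on $\Y_{A_2,B}$, $\Y_{A_2,B_2}$, $\Y_{A,B}$ and $\Coh_{r,B}$
respectively. Interchanging the roles of $(A,s)$ and $(B,s')$ preserves
$\Phi_{12}$ and defines $\Phi_2$, $U_1$ and $\pi_2^*$. Thus each identity below has
a mirror image. As in \eqref{Lambda},
\begin{equation}\label{unfold}
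(\Phi_1^{n-1}\pi_1^*f)(M,s,s')=\int_J\psi(\beta(J))\,f(M/J,s'),
\end{equation}
where $J$ runs over those flags beginning with $s$ for which $B\to M/J$ is
injective.

\begin{lem}\label{rel}
We have
\begin{gather}
\Phi_1U_1=\Phi_1,\qquad U_2\Phi_1=\Phi_1,\qquad U_2\pi_1^*=\pi_1^*,\qquad
U_2\Phi_{12}=\Phi_{12}U_2,\label{easy}\\
\Phi_1\Phi_2=U_2\Phi_{12}\sh{-2h(A_2,B)},\qquad
\Phi_1\pi_2^*=U_2\pi_2^*\Phi\sh{-2h(A_2,B)}.\label{hard}
\end{gather}
\end{lem}

\begin{proof}
The first identity follows from the substitution $t\mapsto t+s'v$, which does
not change $\ol t$. The number $e\cdot\ol t$ is also the pairing of $t$ with the
class of the extension $M\to M/s$. So $\Phi_1f$, like $\pi_1^*f$, depends on $s'$
only through its image in $M/s$. This gives the next two identities.

Replacing $s'$ by $s'+sv$ preserves $\ol M$ and $e'$, and replaces $e$ by
$e-v_*e'$. Therefore
\begin{equation}\label{aver}
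U_2\Phi_{12}f=\int_{v,t,t'}\psi(e\cdot t-v_*e'\cdot t+e'\cdot t')\,
f(\ol M,t,t')\,\sh{2h(B,A)}.
\end{equation}
Since $v_*e'\cdot t=e'\cdot tv$, the substitution $t'\mapsto t'+tv$ gives the
last identity in \eqref{easy}.

On the other hand, $v_*e'\cdot t$ is the Serre pairing of $v\in\Hom(B,A)$ with
$t^*e'\in\Ext^1(A_2,B)$. By orthogonality, integration over $v$ in \eqref{aver}
removes the shift and imposes the condition $t^*e'=0$. This condition means that
$t$ lifts to $M/s$, and the lifts then form a torsor under $\Hom(A_2,B)$. Hence
$$U_2\Phi_{12}f\,\sh{-2h(A_2,B)}=\int_{t:A_2\to M/s}\psi(e\cdot\ol t)
\int_{t':B_2\to\ol M}\psi(e'\cdot t')\,f(\ol M,\ol t,t').$$
The inner integral is $(\Phi_2f)(M/s,t,s')$, which proves the first identity in
\eqref{hard}. The second is the same computation with the variable $t'$ omitted.
\end{proof}

\subsection{The exchange formula}

\begin{prop}\label{exchange}
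For any complex $\G$ on $\Coh_r$ we have, on $\Y_{A,B}$,
$$\omega(A_n)\otimes\Phi_1^{n-1}\pi_1^*\LL_B\G\,\sh{\ep_A(M)}=
\omega(B_n)\otimes\Phi_2^{n-1}\pi_2^*\LL_A\G\,\sh{\ep_B(M)}.$$
\end{prop}

\begin{proof}
By Serre duality, $h(B_2,A_2)-h(A_2,B)=\chi(B,A)$. Using Lemma \ref{rel} on
$\Y_{A,B}$ and its mirror image on $\Y_{A_2,B}$, we obtain
\begin{align*}
\Phi_1\pi_1^*\Phi&=\Phi_1U_1\pi_1^*\Phi=\Phi_1\Phi_2\pi_1^*\sh{2h(B_2,A_2)}\\
&=\Phi_{12}U_2\pi_1^*\sh{2\chi(B,A)}=\Phi_{12}\pi_1^*\sh{2\chi(B,A)},\\
\Phi_1\Phi_{12}&=\Phi_1U_1\Phi_{12}=\Phi_1\Phi_2\Phi_1\sh{2h(B_2,A_2)}\\
&=\Phi_{12}U_2\Phi_1\sh{2\chi(B,A)}=\Phi_{12}\Phi_1\sh{2\chi(B,A)}.
\end{align*}
One application of the first formula and $i-1$ applications of the second turn
$\Phi_1^i\pi_1^*\Phi^i$ into $\Phi_{12}\Phi_1^{i-1}\pi_1^*\Phi^{i-1}$. Put
$D=\deg A-\deg B$. Each application contributes a shift of the form
$2\chi(B_j,A_l)$, which is $2D$ plus a number depending only on $j,l,g$. After
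$n(n-1)/2$ applications we arrive at
$$\Phi_1^{n-1}\pi_1^*\Lambda_B\G=\Phi_{12}^{n-1}\pi_1^*\gamma^*\G\,\sh{n(n-1)D+c},$$
where $c$ depends only on $n$ and $g$. The complex
$\pi_1^*\gamma^*\G=\G(\ol M)$ is its own mirror image. Hence
$$\Phi_1^{n-1}\pi_1^*\Lambda_B\G=\Phi_2^{n-1}\pi_2^*\Lambda_A\G\,\sh{2n(n-1)D}.$$
Finally, let $J$ and $J'$ have rank $n$ and degrees $\delta_A$ and $\delta_B$. By
the definition of $\ep$,
$$\ep_A(M)+\ep_B(M/J)-\ep_B(M)-\ep_A(M/J')=-2n(n-1)D,$$
so the normalization cancels the shift.
\end{proof}

\section{Construction of the sheaves $\Ss_m$}

We prove parts (1)--(3) of Theorem \ref{main} by induction. Let $m\geq1$ and
$N=nm$, and assume them for all smaller positive values of $m$. For $\Ss_0$,
irreducibility and part (3) are contained in Theorem \ref{laumon}.

\subsection{Descent}

\begin{prop}\label{descent}
Let $U\subset\Coh^d_N$ be an open substack of finite type, and ${\mathfrak A}$ a
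finite set of line bundles. There is a bounded complex $\K$ on $U$ such that
$\LL_A\Ss_{m-1}=p_A^*\K$ over $U$ for all $A\in{\mathfrak A}$.
\end{prop}

\begin{proof}
Let $B$ be a line bundle of very negative degree. If $m=1$, then $\LL_B\Li_E$
descends over $U$ by Theorem \ref{fgv}. Since $B$ embeds into each
$A\in{\mathfrak A}$, the assertion follows by repeated use of Proposition
\ref{local}.

Let $m\geq2$. Choose $\delta\leq0$ such that $\delta\leq\deg A$ and
$\delta\leq\delta_A$ for all $A\in{\mathfrak A}$. Call a map $s':B\to M$
{\em generic} if it factors through no subsheaf $V\subset M$ with $\rk V\leq n$
and $\deg V\geq\delta$. Such $V$ are parametrized by finitely many Quot schemes,
proper over $U$, and they satisfy $\dim\Hom(B,V)\leq n|\deg B|+O(1)$. The spaces
$\Hom(B,M)$ form a vector bundle over $U$ of rank $r=N|\deg B|+O(1)$. So the
generic maps form an open substack $U'$ of this bundle. Since $N>n$, its
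complement has codimension at least $c$ in every fiber, where $c\to\infty$ as
$\deg B\to-\infty$.

We claim that for $A\in{\mathfrak A}$, on the stack of all $(M,s,s')$ with
$(M,s')\in U'$ and $s:A\inj M$,
\begin{equation}\label{two}
(\LL_A\Ss_{m-1})(M,s)=(\LL_B\Ss_{m-1})(M,s').
\end{equation}
The generic map $s'$ factors neither through the saturation of $s(A)$, nor
through the saturation of any $J$ beginning with $s$. Hence
$(M,s,s')\in\Y_{A,B}$, and $B\to M/J$ is injective for every such $J$. By
induction,
$$\Ss_{m-1}(M/J)=(\LL_B\Ss_{m-2})(M/J,s').$$
In view of \eqref{unfold}, the left side of \eqref{two} is the left side of
Proposition \ref{exchange} for $\G=\Ss_{m-2}$.

The right side of \eqref{two} is an integral over the flags $J'$ beginning with
$s'$. In the same way, the integral over the open part where $A\to M/J'$ is
injective is the right side of Proposition \ref{exchange}. To prove \eqref{two},
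it remains to show that the integral over the closed complement vanishes. This
may be checked at a geometric point $(M,s,s')$.

On the complement, the saturation $V$ of $J'$ has rank $n$ and contains the images
of both $s$ and $s'$. After stratifying, $J'\mapsto V$ is a morphism to a Quot
scheme. By \eqref{tors} for $\Ss_{m-1}$, the integral over its fiber is a shift of
$$(\Lambda_B\Li_E)(V,s')\otimes\Ss_{m-1}(M/V).$$
By part (1) of the theorem for $m=1$,
$$(\LL_B\Li_E)(V,s')=\Ss_1(V)=(\LL_A\Li_E)(V,s).$$
But $s'$ is generic, so $\deg V<\delta\leq\delta_A$. Thus $V$ has no subsheaf of
rank $n$ and degree $\delta_A$, and the last expression is an integral over the
empty set. This proves \eqref{two}.

Let $p':U'\to U$ be the projection. The cone of the trace map
$p'_!\Ql\sh{2r}\to\Ql$ lies in degrees $\leq-2c$ for the ordinary $t$--structure.
Over $U$, the complexes $\LL_A\Ss_{m-1}$, $A\in{\mathfrak A}$, lie in an interval of
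degrees $[a_0,a_1]$ which is independent of $B$. Choose $B$ so that
$2c\geq a_1-a_0+2$, and put
$$\K=\tau_{\geq a_0}\bigl(p'_!\,\LL_B\Ss_{m-1}\sh{2r}\bigr).$$
By base change and \eqref{two},
$$p_A^*\K=\tau_{\geq a_0}\bigl(\LL_A\Ss_{m-1}\otimes p_A^*p'_!\Ql\sh{2r}\bigr)
=\LL_A\Ss_{m-1}.\qedhere$$
\end{proof}

\subsection{Constant terms and Laumon's functor}
For a complex $\G$ write $(C_Q\G)(P)=\int_{M\in\EE(Q,P)}\G(M)$.

\begin{lem}\label{ct}
On the stack of triples $(P,Q,s:A\inj P)$,
$$\int_{M\in\EE(Q,P)}(\Lambda_A\G)(M,s)=(\Lambda_AC_Q\G)(P,s)\,\sh{2\chi(Q,J)},$$
where $J$ has rank $n$ and degree $\delta_A$. If $\rk P<n$, the right side is
understood to be zero.
\end{lem}

\begin{proof}
The map $M\mapsto M/s$ makes $\EE(Q,P)$ a torsor under $\EE(Q,A)$ over
$\EE(Q,P/s)$. Consider the integral defining $(\Phi f)(M,s)$. Translation by
$e''\in\EE(Q,A)$ adds to $e\cdot t$ the pairing of $e''$ with the projection of $t$
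to $Q$. By orthogonality, only the maps $t:A_2\to P/s$ contribute. Thus
integration over extensions of $Q$ commutes with $\Phi$, up to the shift
$\sh{2\chi(Q,A)}$. The same torsor shows that it commutes with $\gamma^*$, up to
the same shift. Apply this to $A_1,\ldots,A_n$ in turn.
\end{proof}

Fix $A$, and let $\F_i=\Phi^{n-i}\gamma^*\Ss_{m-1}$, a complex on
$\Coh_{N-i+1,A_i}$. For coherent sheaves $P,Q$ on $X_{\ol k}$ with
$\rk P+\rk Q=N-i+1$, and an arbitrary map $s_0:A_i\to Q$, put
$$I_i(Q,s_0)=\int_{M\in\EE(Q,P)}\ \int_{s\text{ lifting }s_0}\F_i(M,s).$$

\begin{lem}\label{van}
Suppose that $\Ext^1(A,P)=0$ and that $n$ does not divide $\rk P$. Then
$I_i(Q,s_0)=0$ for $2\leq i\leq n$ and all $(Q,s_0)$.
\end{lem}

\begin{proof}
We first show that $I_1(Q,s_0)=0$ for injective $s_0$. Choose a line bundle $A'$
which embeds into $P$. Apply Proposition \ref{descent} to
${\mathfrak A}=\{A,A'\}$ and to an open substack containing all extensions of $Q$
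by $P$. The lifts of $s_0$ are injective and form a torsor under $\Hom(A,P)$. So
$I_1(Q,s_0)$ is a twist and shift of $(C_Q\K)(P)$. We may also compute the latter
by means of $A'\inj P$ and Lemma \ref{ct}. It vanishes because $n\nmid\rk Q$, so
that $C_Q\Ss_{m-1}=0$ by induction.

Now let $i<n$, and let $s_0:A_i\inj Q$ have cokernel $\ol Q$ and class
$e\in\Ext^1(\ol Q,A_i)$. The map $(M,s)\mapsto M/s$ identifies the domain of
integration in $I_i(Q,s_0)$ with $\EE(\ol Q,P)$. The class of the extension
$M\to M/s$ is the pull-back of $e$. Therefore
$$I_i(Q,s_0)=\int_{t_0:A_{i+1}\to\ol Q}\psi(e\cdot t_0)\,I_{i+1}(\ol Q,t_0).$$
If the left side vanishes for all $e$, then $I_{i+1}(\ol Q,t_0)=0$ for all $t_0$
by Fourier inversion. The lemma follows by induction on $i$.
\end{proof}

\subsection{Cleanness and irreducibility}
Call $M$ {\em good} if $\Ext^1(A,M)=0$. This is an open condition, and it is
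inherited by quotients.

\begin{prop}\label{clean}
Over the good locus of $\Coh^d_N$, the complex $\LL_A\Ss_{m-1}\sh{\chi(A,M)}$ is
an irreducible perverse sheaf or zero.
\end{prop}

\begin{proof}
The map $\gamma$ is a vector bundle stack, so $\F_n$ is an irreducible perverse
sheaf up to a shift. This settles the case $n=1$. Let $n\geq2$. Then $\Omega$ has
a non-zero section, so $\Ext^1(A_i,M)=0$ for good $M$ and all $i\geq1$.

Let $2\leq i\leq n$. Over the good sheaves $M$ of rank $N-i+1$, the spaces
$\Hom(A_i,M)$ form a vector bundle ${\mathcal E}_i$, whose dual is
$\EE(M,A_{i-1})$. The good locus of $\Coh_{N-i+2,A_{i-1}}$ is open in this dual
bundle. There $\F_{i-1}$ is, up to a shift, the Fourier transform of $j_!\F_i$,
where $j$ is the inclusion of the injective maps into ${\mathcal E}_i$.

We will show that $j_!\F_i=j_*\F_i$. Then $j_!\F_i$ is an intermediate extension,
and by descending induction each $\F_i$ is, on the good locus, zero or a shifted
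irreducible perverse sheaf. The shift which makes $\F_1$ perverse is the sum of
the relative dimension of $\gamma$ and the ranks of the bundles ${\mathcal E}_i$.
This sum is the right side of \eqref{eps}, as required.

Consider the stack of triples $(P,T,s_0)$, where $P$ is a good vector bundle of
rank $N-i+1$, $T$ is a torsion sheaf, and $s_0:A_i\to T$. Let $\V$ classify, in
addition, an extension $M\in\EE(T,P)$ and a lift $s$ of $s_0$. Since
$\Hom(T,P)=\Ext^1(A_i,P)=0$, the projection $\pi$ of $\V$ to the stack of triples
is a vector bundle, with fiber $\Ext^1(\on{Cone}(s_0),P)$.

The map $\rho:\V\to{\mathcal E}_i$ which remembers $(M,s)$ is open in a relative
Quot scheme, and it is smooth because $\Ext^1(P,T)=0$. It is invariant under
dilations, which only rescale the embedding $P\inj M$. By contraction,
$z^!\rho^*j_!\F_i=\pi_!\rho^*j_!\F_i$. The stalks of the right side are the
integrals $I_i(T,s_0)$. They vanish by Lemma \ref{van}, since $n\nmid N-i+1$.

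As $\rho$ is smooth, we get $(\rho z)^!j_!\F_i=0$. Every geometric point $(M,s)$ of
${\mathcal E}_i$ with non-injective $s$ has the form $(P\oplus T,s_0)$, and so lies
in the image of $\rho z$. Thus the $!$--restriction of $j_!\F_i$ to the complement
of the image of $j$ is zero, that is, $j_!\F_i=j_*\F_i$.
\end{proof}

\subsection{Proof of parts (1)--(3) of Theorem \ref{main}}
Given $U$, fix $A^0$ so negative that every $M\in U$ is good for $A^0$ and admits
an embedding of $A^0$. Then $p_{A^0}$ is a smooth surjection over $U$ with
geometrically connected fibers. Apply Proposition \ref{descent} to any finite set
containing $A^0$. By Proposition \ref{clean} and smooth descent, $\K$ is perverse,
it is irreducible or zero, and up to isomorphism it does not depend on the finite
set. For the same reason the sheaves $\K$ for different $U$ are compatible with
restriction.

Define $\Ss_m$ on $\Coh^d_N$ as the intermediate extension of $\K$ from any $U$ on
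which $\K\neq0$, and as zero if there is no such $U$. Its restriction to each $U$
is the corresponding $\K$. This proves (1).

The right side in (3) is a shift of a perverse sheaf which is irreducible or
zero. So it suffices to prove (3) over open substacks of finite type, and after a
smooth surjective base change with geometrically connected fibers. Put
$c(P,Q)=(n+1)(b\deg P-a\deg Q)$; this number is additive in $P$.

If $\rk P>0$, we make the base change which adds an embedding $s:A\inj P$, with
$A$ very negative. Apply (1), Lemma \ref{ct} and the induction hypothesis. The
constant term vanishes if $n\nmid\rk P$. Otherwise it equals
$$(\LL_A\Ss_{a-1})(P,s)\,\Ss_b(Q)\,\sh{c(P/J,Q)+\ep_A(M)-\ep_A(P)+2\chi(Q,J)}.$$
The first factor is $\Ss_a(P)$. By Riemann--Roch,
$$\ep_A(M)-\ep_A(P)+2\chi(Q,J)=(n+1)(b\,\delta_A-\deg Q)=c(J,Q).$$
So the total shift is $c(P,Q)$.

If $P$ is torsion, we add an embedding $s_0:A\inj Q$ instead, and integrate
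$(\LL_A\Ss_{m-1})(M,s)$ over all $M\in\EE(Q,P)$ and all lifts $s$ of $s_0$. By (1)
the result is $(C_Q\Ss_m)(P)\sh{-2\deg P}$. On the other hand, each $J$ in
\eqref{Lambda} is torsion-free, so it embeds into $Q$. For a given $J\subset Q$,
the pairs consisting of $M$ and a lift of $J$ form the stack $\EE(Q/J,P)$, through
$M\mapsto M/J$. Since $\ep_A(M)-\ep_A(Q)=(n-1)\deg P$, the induction hypothesis
shows that the same integral equals
$$\Li_E(P)\,\Ss_m(Q)\,\sh{(n+1)(m-1)\deg P+(n-1)\deg P}.$$
Comparing the two expressions, we obtain (3).

For (2) it remains to see that $\Ss_m\neq0$ on $\M^d_N$. For $m=1$ this follows
from Theorem \ref{fgv}. For $m\geq2$ apply (3) to vector bundles $P,Q$ of ranks
$n$ and $N-n$ and of total degree $d$, at which $\Ss_1$ and $\Ss_{m-1}$ have
non-zero stalks.\qed

\section{The Hecke property and residual forms}

\subsection{The first Hecke functor}
Put ${\mathsf H}=H^1\sh{1-N}$ and $\B=E\boxtimes\Ss_m$. We work over an open
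substack of $\M^d_N$ of finite type on which $\Ss_m\neq0$.

Let $\pi:\V\to\Coh^1_0\times\M_N$ be the vector bundle of extensions
$0\to M\to M'\to T\to0$, and let $\K=\Ss_m(M')$. This complex is equivariant under
dilations. By contraction, part (3) and \eqref{tors},
$$z^!\K=\pi_!\K=\B\sh{-N-m},\qquad \pi_*\K=z^*\K=\B\sh{m-N}.$$
The complement of the zero section is the Hecke correspondence, which is proper
over $X\times\M_N$. Let $u$ be the Chern class of the line bundle $\Gamma(X,T)$ on
$\Coh^1_0=X\times B{\mathbb G}_m$. The $*$--direct image of $\B$ along
$B{\mathbb G}_m$ is $\B[u]=\bigoplus_{j\geq0}\B\sh{-2j}$. So the triangle attached
to the zero section and its complement gives, on $X\times\M_N$, a triangle
$$\B[u]\sh{-N-m}\longrightarrow\B[u]\sh{m-N}\longrightarrow{\mathsf H}\Ss_m,$$
whose arrows commute with $u$.

Since $\B$ is an irreducible perverse sheaf up to a shift, the first arrow acts on
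perverse cohomology as a scalar multiple of $u^m$. The scalar is non-zero,
because ${\mathsf H}\Ss_m$ is bounded. Let
$\iota:\B\sh{m-N}\to{\mathsf H}\Ss_m$ be the map from the lowest perverse
cohomology. We conclude that
\begin{equation}\label{first}
(\iota,u\iota,\ldots,u^{m-1}\iota):\ \bigoplus_{j=0}^{m-1}\B\sh{m-N-2j}
\longrightarrow{\mathsf H}\Ss_m
\end{equation}
is an isomorphism. This is part (4) for $i=1$.

\subsection{The other Hecke functors}\label{other}
Let ${\mathsf H}^{(i)}$ be the $i$th iterate of ${\mathsf H}$. It is the integral
over chains $M=M_0\subset\ldots\subset M_i$, and takes values on
$X^i\times\M_N$. We use the following consequence of Springer theory
(\cite{FGV}, Sect.~1; \cite{Ga}, Sect.~1). For any $\K$, the complex
${\mathsf H}^{(i)}\K$ has a functorial $S_i$--equivariant structure, which is the
obvious one away from the diagonals. The sign-isotypic part of its restriction to
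the main diagonal is $H^i\K\sh{-i(N-1)}$ for $i\leq N$, and zero for $i>N$.

Iterating \eqref{first}, we obtain
\begin{equation}\label{iter}
{\mathsf H}^{(i)}\Ss_m\sh{i(N-1)}=E_m^{\boxtimes i}\boxtimes\Ss_m.
\end{equation}
The lowest perverse cohomology is a shift of the irreducible sheaf
$E^{\boxtimes i}\boxtimes\Ss_m$. So $S_i$ acts on it by the permutation of factors,
multiplied by a character $\varepsilon_i$.

We determine $\varepsilon_i$ by an argument from \cite{Ga}, Sect.~2. If $i>N$ and
$\varepsilon_i$ were the sign character, the sign-isotypic part on the main
diagonal would contain $\on{Sym}^iE\boxtimes\Ss_m\neq0$, a contradiction. Since
${\mathsf H}^{(i+1)}={\mathsf H}^{(i)}{\mathsf H}$, the character $\varepsilon_i$ is
the restriction of $\varepsilon_{i+1}$. Hence all the $\varepsilon_i$ are trivial.

The other summands of \eqref{iter} are obtained from the lowest one by applying
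the monomials $u_1^{j_1}\cdots u_i^{j_i}$ with $0\leq j_l<m$, where $u_l$ is the
Chern class of $\Gamma(X,M_l/M_{l-1})$. Away from the diagonals $S_i$ permutes these
line bundles, so \eqref{iter} is $S_i$--equivariant there. The perverse cohomology
sheaves of \eqref{iter} are external products of local systems with $\Ss_m$, so on
them it is equivariant everywhere.

Now restrict to the main diagonal and take the sign-isotypic part. We find that
$H^i\Ss_m$ has the same perverse cohomology as $\wedge^iE_m\boxtimes\Ss_m$. It is
also a direct summand of $E_m^{\otimes i}\boxtimes\Ss_m$, and hence is the direct
sum of its shifted perverse cohomology sheaves. This completes the proof of
Theorem \ref{main}.\qed

\subsection{Proof of Theorem \ref{fun}}
Let $f_m$ be the function of $\Ss_m$ on $M_N$. By Theorem \ref{main}(1),
$S'_{E,m}(M,s)=f_m(M)$. We check that $f_m$ has the properties listed in Theorem
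\ref{MWthm}.

We have $f_1\neq0$ by \cite{FGKV}, Theorem 3.1. Theorem \ref{main}(3) then gives
$f_m\neq0$ by induction.

For a rational point $x$, formula \eqref{eigen} follows from Theorem
\ref{main}(4). If $x$ has degree $r$, consider \eqref{iter} with $ir$ in place of
$i$, at a point of $X^{ir}$ in which each geometric point above $x$ is repeated $i$
times. Take the sign-isotypic part for $S_i^r$, and the trace of the Frobenius
composed with the cyclic permutation of the $r$ blocks. By the equivariance
proved in Sect.~\ref{other}, the result is \eqref{eigen}.

We prove square-integrability by induction on $m$. By \eqref{eigen} with $i=N$, the
function $|f_m|$ is invariant under tensoring with line bundles. So its norm in
degree $d$ is periodic in $d$. All but finitely many bundles $M$ of degree $d$ have
two consecutive Harder--Narasimhan slopes differing by more than
$\max(0,2g-2)$. Such a bundle splits as $M=P\oplus Q$, where $P$ has the greater
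slope and $\Hom(P,Q)=\Ext^1(Q,P)=0$. By Theorem \ref{main}(3), $f_m(M)=0$ unless
$\rk P=na$ and $\rk Q=nb$.

In the latter case put $\nu=b\deg P-a\deg Q>0$, so that
$\chi(Q,P)=n\nu-abn^2\ka$. The groupoid $\EE(Q,P)$ has a single object, with
$q^{\chi(Q,P)}$ automorphisms. Hence
$$f_m(M)=q^{\chi(Q,P)-(n+1)\nu/2}f_a(P)f_b(Q).$$
Since $|\Aut M|=q^{\chi(Q,P)}|\Aut P||\Aut Q|$, we obtain
$$\frac{|f_m(M)|^2}{|\Aut M|}=q^{-\nu-abn^2\ka}\,
\frac{|f_a(P)|^2}{|\Aut P|}\,\frac{|f_b(Q)|^2}{|\Aut Q|}.$$
For fixed $a$ and $d$, the number $\nu$ determines $\deg P$ and $\deg Q$. The norms of
$f_a$ and $f_b$ are finite by induction, and bounded by periodicity. So the sum
over $M$ is dominated by a multiple of $\sum_{\nu>0}q^{-\nu}$, up to finitely many
terms. By Theorem \ref{MWthm} we may take $f_{\sigma,m}=f_m$.

Finally, apply Theorem \ref{main}(1) to the inclusion $A\subset M$, and group the
terms of \eqref{Lambda} according to the saturation $V$ of $J$. By \eqref{tors} and
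the case $m=1$, each $V$ contributes $q^{-c/2}f_1(V)f_{m-1}(M/V)$, where
\begin{align*}
c&=\ep_A(M)-\ep_A(V)-(n-1)(m-1)(\deg V-\delta_A)\\
&=(n-1)(\deg M-m\deg V)+2\ka n^2(m-1).
\end{align*}
This is \eqref{expansion}. Only the finitely many $V$ with $\deg V\geq\delta_A$
contribute.\qed

\section{Complements and some open problems}

\subsection{}
The restriction to the good locus in Proposition \ref{clean} cannot be dropped,
even for $m=1$. Take $n=2$, $A=\Omega$ and $\deg M=2g-2$. The complex $\Ss'_E$ is then
supported on the locus where $M/s\simeq\OO$. On the smooth chart
$\Ext^1(\OO,\Omega)={\mathbb A}^1$ of this locus it equals
$\int_{t\neq0}\psi(et)$, which is the Fourier transform of a reducible perverse
sheaf. Thus the first assertion of Conjecture 3.1 of \cite{FGKV} must be read over
an open substack, as it is in \cite{La2,FGV}. Descent, by contrast, holds
everywhere.

\subsection{}
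Let $k=\Fq$, and consider a general Arthur parameter
$\bigoplus_jE^{(j)}\otimes\on{Sym}^{m_j-1}$ for $GL_N$, with irreducible local
systems $E^{(j)}$. The compactified Eisenstein series of Braverman and Gaitsgory
(\cite{BG}, Sect.~2.3) intertwines the Hecke functor of a representation of $GL_N$
with that of its restriction to a Levi subgroup. Apply it to the external product
of the sheaves $\Ss_{E^{(j)},m_j}$, and sum over all degrees. By Theorem
\ref{main}(4), the result is an infinite direct sum of complexes which has the
Hecke property with eigenvalue $\bigoplus_jE^{(j)}_{m_j}$.

This object is non-zero. Choose bundles $M_j$ at which the factors have non-zero
stalks, and twist them by line bundles of rapidly decreasing degrees. Over
$\bigoplus_jM_j$, the compactified space of parabolic reductions with these degrees
is a single point, given by the Harder--Narasimhan filtration. The stalk there is a
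shift of the product of the chosen stalks. We make no claim about the perversity
or irreducibility of these complexes.

\subsection{}
Two parts of the discrete spectrum are not covered here. The first comes from
unramified $\sigma$ which are irreducible but not geometrically so; for them Theorem
\ref{fgv} is not available. The second comes from ramified $\sigma$. Proposition
\ref{exchange} holds for an arbitrary complex $\G$, so one may hope that the
iteration continues in the ramified case, each section leaving behind a level
structure. However, the dilations in the proof of Proposition \ref{clean} move that
level structure, and we do not know how to prove cleanness.

\begin{thebibliography}{FGKV}

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\em Faisceaux
pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem[BSV]{BSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, {\em Relative
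Langlands duality}, arXiv:2409.04677.

\bibitem[BZ]{BZ} J. Bernstein, A. Zelevinsky, {\em Induced representations of
reductive $p$--adic groups I}, Ann. Sci. ENS {\bf 10} (1977), 441--472.

\bibitem[BG]{BG} A. Braverman, D. Gaitsgory, {\em Geometric Eisenstein series},
Invent. Math. {\bf 150} (2002), 287--384.

\bibitem[Dr]{Dr} V. Drinfeld, {\em Two-dimensional $\ell$--adic representations
of the fundamental group of a curve over a finite field and automorphic forms on
$GL(2)$}, Amer. J. Math. {\bf 105} (1983), 85--114.

\bibitem[FGKV]{FGKV} E. Frenkel, D. Gaitsgory, D. Kazhdan, K. Vilonen,
{\em Geometric realization of Whittaker functions and the Langlands conjecture},
J. Amer. Math. Soc. {\bf 11} (1998), 451--484.

\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, {\em On the geometric
Langlands conjecture}, J. Amer. Math. Soc. {\bf 15} (2002), 367--417.

\bibitem[FN]{FN} E. Frenkel, B. C. Ng\^o, {\em Geometrization of trace formulas},
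arXiv:1004.5323.

\bibitem[Ga]{Ga} D. Gaitsgory, {\em On a vanishing conjecture appearing in the
geometric Langlands correspondence}, Ann. of Math. {\bf 160} (2004), 617--682.

\bibitem[GR]{GR} D. Gaitsgory, S. Raskin, {\em Geometric Langlands in positive
characteristic from characteristic zero}, preprint (2025).

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis, D. Soudry, {\em The descent map from
automorphic representations of $GL(n)$ to classical groups}, World Scientific,
2011.

\bibitem[JS]{JS} H. Jacquet, J. Shalika, {\em On Euler products and the
classification of automorphic forms II}, Amer. J. Math. {\bf 103} (1981),
777--815.

\bibitem[JL]{JL} D. Jiang, B. Liu, {\em On Fourier coefficients of automorphic
forms of $GL(n)$}, Int. Math. Res. Not. (2013), no. 17, 4029--4071.

\bibitem[Laf]{Laf} L. Lafforgue, {\em Chtoucas de Drinfeld et correspondance de
Langlands}, Invent. Math. {\bf 147} (2002), 1--241.

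\bibitem[LM]{LM} E. Lapid, Z. Mao, {\em Local Rankin--Selberg integrals for Speh
representations}, arXiv:1806.10528.

\bibitem[La1]{La1} G. Laumon, {\em Correspondance de Langlands g\'eom\'etrique
pour les corps de fonctions}, Duke Math. J. {\bf 54} (1987), 309--359.

\bibitem[La2]{La2} G. Laumon, {\em Faisceaux automorphes pour $GL_n$: la
premi\`ere construction de Drinfeld}, arXiv:alg-geom/9511004.

\bibitem[La3]{La3} G. Laumon, {\em Transformation de Fourier, constantes
d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IHES {\bf 65}
(1987), 131--210.

\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, {\em Le spectre r\'esiduel de
$GL(n)$}, Ann. Sci. ENS {\bf 22} (1989), 605--674.

\bibitem[PS]{PS} I. Piatetski-Shapiro, {\em Euler subgroups}, in: Lie groups and
their representations, Halsted, 1975, 597--620.

\bibitem[Sha]{Sha} J. Shalika, {\em The multiplicity one theorem for $GL_n$},
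Ann. of Math. {\bf 100} (1974), 171--193.

\end{thebibliography}

\end{document}
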